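# Loop-erased bumping routes in the Robinson–Schensted–Knuth correspondence on the torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** A bumping route records which of Greene's invariants depend on one extreme letter of the input. We study the same question for a typical entry of a doubly periodic array of independent exponential variables. Using an RSK-type bijection between arrays and spanning trees, we prove that the route of an entry is exactly a loop-erased random walk. We deduce that optimal families of disjoint paths whose densities differ by $\delta$ disagree on a fraction $\delta^{3/4+o(1)}$ of the entries.

## 1. Introduction

### 1.1. Notations

Fix $L\ge3$ and let $\mathbb T=(\mathbb Z/L\mathbb Z)^2$. The *site* $x=(i,j)$ lies in the column $i$, the row $j$ and the antidiagonal $i+j$. The unit vectors are $\mathbf e_1,\mathbf e_2$. An *array* is a function $W\colon\mathbb T\to[0,\infty)$, also viewed as a periodic function on $\mathbb Z^2$, and $|W|$ is the sum of its $L^2$ entries. The *random array* has independent entries with the law $\operatorname{Exp}(1)$.

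We put $\Delta=\{(p,q):p,q\ge0,\ p+q\le1\}$, and $|P|=k+l$ for $P=(k,l)$.

### 1.2. Greene invariants and bumping routes

By Greene's theorem [Gre74], the first $k$ rows of the RSK shape of a word have as many boxes as the largest union of $k$ increasing subsequences has letters.

Marciniak, Maślanka and Śniady [MMŚ21, Proposition 3.1] showed that the bumping route of $m+\frac12$ in the recording tableau of $\xi_1,\xi_2,\dots$ is the trajectory of an extra letter $\infty$ placed after $\xi_m$. At time $t$ this letter is in one of the first $k$ rows exactly when every optimal union of $k$ increasing subsequences uses it. A bumping route is therefore *the boundary, in the plane of the indices $(k,t)$, between the Greene invariants which use a given letter and those which do not.*

For random input this boundary has a deterministic limit [RŚ16] and becomes a Poisson process near the axis [MMŚ21]. Gaussian fluctuations of its endpoint are studied in [MŚ23].

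### 1.3. The main problem: the route of a typical entry

These results concern a letter on the edge of the permutation matrix, which affects a single row of the shape. How does RSK depend on a typical entry? Worst-case bounds are known [BL12], and so are scaling exponents for optimal families of paths [BGHH22], but we know of no description of the analogue of the bumping route. We give one for periodic boundary conditions, where every entry is typical.

A *family* is a permutation $\pi$ of $\mathbb T$ with $\pi(x)-x\in\{0,\mathbf e_1,\mathbf e_2\}$. Equivalently, it is a collection of disjoint closed up-right paths. It *uses* $x$ if $\pi(x)\ne x$, and its weight $W(\pi)$ is the sum of the entries it uses.

The *class* $P(\pi)=(k,l)$ consists of the total horizontal and vertical winding numbers. The family uses $k+l$ sites of each antidiagonal, and the possible classes are the lattice points of $L\Delta$. The *Greene invariants* of $W$ are
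$$G(P)=\max\{W(\pi):P(\pi)=P\}.$$

### 1.4. The shape of an array

Let $\mathcal V$ be the set of lattice points of $L\Delta$, without those strictly inside the hypotenuse. A *shape* is a concave function $G$ on $L\Delta$ such that $G(0,0)=0$, $G$ is constant on the hypotenuse, and the domains of linearity of $G$ form a triangulation with the vertex set $\mathcal V$.

Let $\gamma$ be the triangle containing the hypotenuse. Its third vertex $P_0$ satisfies $|P_0|=L-1$, since otherwise $\gamma$ would contain a further point of $\mathcal V$. All other triangles have area $\frac12$.

**Proposition 1.1.** *Almost surely the Greene invariants of the random array are the values of a shape, and each class $P\in\mathcal V$ contains a unique optimal family $\pi_P$.*

This is proved in Section 2.4.

Let $\Gamma$ be the graph whose vertices are the triangles, two being adjacent if they share a side. For an oriented edge $e=(t,t')$ let $e^+$ and $e^-$ be the right and the left endpoint of this side. Let $n_e$ be the vector $e^+-e^-$ rotated counterclockwise by $90^\circ$. If $B(t)$ is the gradient of $G$ on $t$, then
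$$B(t)-B(t')=c_e\,n_e\qquad\text{for some }c_e=c_{-e}>0. \tag{1.1}$$

Rank the rows, and the columns, by decreasing sums. Then $\pi_{(k,0)}$ consists of the first $k$ rows and $\pi_{(0,l)}$ of the first $l$ columns. If the row $j$ has rank $r$, let $\alpha_j$ be the triangle with the side $[(r-1,0),(r,0)]$. If the column $i$ has rank $r$, let $\beta_i$ be the triangle with the side $[(0,r-1),(0,r)]$.

### 1.5. The law of the route

Following Section 1.2, we define the *route* of a site $x$ as the set of edges $e$ of $\Gamma$ such that exactly one of $\pi_{e^+},\pi_{e^-}$ uses $x$.

**Theorem 1.2** (The main result, exact form). *For the random array, the route of $x=(i,j)$ is almost surely a simple path from $\alpha_j$ to $\beta_i$. Given $G$ and the two rankings, it has the law of the loop-erasure of the random walk on $\Gamma$ with resistances $c_e$, started at $\alpha_j$ and stopped at $\beta_i$.*

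The proof is in Section 3.1.

### 1.6. How different are two optimal families?

For interior points $u,v$ of $\Delta$, let $D_L(u,v)$ be the expected fraction of sites used by exactly one of $\pi_{\lfloor Lu\rfloor}$ and $\pi_{\lfloor Lv\rfloor}$. If the routes were close to smooth curves, as classical bumping routes are, then $D_L(u,v)$ would be of order $\|u-v\|$. It is much larger.

**Theorem 1.3** (The main result, asymptotic form). *Let $u$ be an interior point of $\Delta$ and let $\varepsilon>0$. For all $v$ close enough to $u$,*
$$\|u-v\|^{3/4+\varepsilon}\le\liminf_{L\to\infty}D_L(u,v)\le\limsup_{L\to\infty}D_L(u,v)\le\|u-v\|^{3/4-\varepsilon}.$$

The proof is completed in Section 6.

Optimal families are ground states of a dimer model with independent random costs; see [DVP25] for the history of such models. Simulations suggest that their domain walls have fractal dimension $5/4$ [Mid00, Car+21]; related conjectures for the assignment problem appear in [CSS26]. Walls of dimension $5/4$ at mutual distance $1/\delta$ cover a fraction $\delta^{3/4}$ of the sites. Theorem 1.3 proves the prediction in this form for exponential arrays.

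The decreasing sequence $\lambda_k=G(k,k)-G(k-1,k-1)$, $1\le k<L/2$, plays the role of the rows of the RSK shape.

**Corollary 1.4.** *The expected number of $k$ with $\partial\lambda_k/\partial W_x\ne0$ tends to infinity with $L$.*

*Proof.* The derivative $\partial G(P)/\partial W_x$ is the indicator that $\pi_P$ uses $x$. So the expectation is at least $\sum D_L(u,v)$ for any finite collection of disjoint segments $[u,v]$ in the open diagonal of $\Delta$. Fix $M$. By Theorem 1.3 and Vitali's covering theorem, there is such a collection which covers half of the diagonal and satisfies $\liminf_L D_L(u,v)\ge M\|u-v\|$ on each segment. ∎

### 1.7. Open problems

Our results concern the torus, and in Theorem 1.3 the limit $L\to\infty$ is taken first. They suggest the following statements, which we do not prove.

**Conjecture 1.5.** *The expected length of a route is $L^{5/4+o(1)}$. Deleting a uniformly chosen letter from a uniformly random permutation of length $n$ changes on average $n^{1/8+o(1)}$ rows of its RSK shape.*

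### 1.8. Overview of the paper. Sketch of the proofs

In Section 2 we construct a volume-preserving bijection which encodes an array by its shape and a labelled spanning tree of $\Gamma$. The route of one site is a path in this tree, which gives Theorem 1.2 in Section 3.

The bijection is a zero-temperature form of the spectral transform of Kenyon and Okounkov [KO06], and $\Gamma$ is the tropical spectral curve, as in [BB24]. Our inversion formula is a tropical version of Fock's formula [Foc15], whose tropical limit was recently studied by George [Geo26]. Labelled trees are the cells of a tropical Jacobian [MZ08, ABKS14]. We need surjectivity, the preservation of volume and the link with the optimal families, and we prove all three directly.

In Section 4 we find the limit of the shape. The areas of the faces of $\Gamma$ serve as coordinates, as the areas of the holes of an amoeba do in [KO06]. The Jacobian of this change cancels the sum over trees.

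In Section 5 we show that the random walk dual to $\Gamma$ becomes Brownian after a mild change of measure. In Section 6 we obtain $3/4$ as the non-intersection exponent of $\mathrm{SLE}_2$ and Brownian motion, familiar from [Ken00, LSW01, Mas09].

## 2. RSK on the torus

Subtracting a constant from an antidiagonal preserves the optimal families and changes $G$ by a multiple of $k+l$. We may therefore work with *reduced* arrays, whose minimum on each antidiagonal is zero. A shape is *reduced* if $B(\gamma)=0$.

### 2.1. Height functions and potentials

Split every site into a *source* and a *target*, and join the source $x$ to the targets $x$, $x+\mathbf e_1$, $x+\mathbf e_2$. The families are the perfect matchings of the resulting honeycomb graph. Its faces in the plane correspond to the unit squares, which we name after their lower-left corners. The target $y$ touches the faces $y-\mathbf e_1$, $y-\mathbf e_2$ and $y^-:=y-\mathbf e_1-\mathbf e_2$.

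A function on $\mathbb Z^2$ has *slope* $B=(B_1,B_2)$ if translation by $L\mathbf e_r$ adds $B_r$ to it. The *height function* of $\pi$ is defined on the faces by $h(0)=0$ and
$$\begin{aligned}h(x)-h(x-\mathbf e_2)&=\mathbb 1[\pi(x)=x+\mathbf e_1],\\ h(x-\mathbf e_1)-h(x)&=\mathbb 1[\pi(x)=x+\mathbf e_2],\\ h(x-\mathbf e_1)-h(x-\mathbf e_2)&=\mathbb 1[\pi(x)\ne x].\end{aligned}\tag{2.1}$$
Its slope is $(-l,k)$. Conversely, an integer function of this slope whose three differences (2.1) lie in $\{0,1\}$ defines a family of class $(k,l)$.

The symmetric difference of two families consists of disjoint cycles, across which the difference of the heights changes by one. If the classes $P,P'$ differ, one of these cycles has a non-zero homology class parallel to $P-P'$. Two cycles with non-parallel homology classes meet, and so they share an edge.

Put $K(x,y)=W_x\,\mathbb 1[x=y]$. A function $\psi$ of slope $B$ on the targets *supports* $\pi$ if, for every source $x$, the target $y=\pi(x)$ minimizes $K(x,y)+\psi(y)$ among the three neighbours of $x$. For every family,
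$$\sum_{x\in\mathbb T}\big[K(x,\pi(x))+\psi(\pi(x))-\psi(x)\big]=|W|-W(\pi)+B\cdot P(\pi).$$
Hence, if $\psi$ supports some family, it supports exactly the families which maximize $W(\pi)-B\cdot P(\pi)$. We call these *$B$-optimal*.

### 2.2. Labelled trees and the inversion formula

Fix a reduced shape. *Labels* are real numbers $a_e$ on the oriented edges of $\Gamma$ with $a_e+a_{-e}=c_e$. A *flow* is an antisymmetric integer function $\varphi$ on the oriented edges, and $\partial\varphi(t)$ is its total outflow from $t$. We write functions on the vertices of $\Gamma$ as formal sums of triangles. For an integer function $d$ with zero sum put
$$\mathcal E(\varphi)=\sum_e\Big[a_e\varphi_e+c_e\binom{\varphi_e}2\Big],\qquad\Theta(d)=\min\{\mathcal E(\varphi):\partial\varphi=d\}.$$
Each edge is counted once, and its term does not depend on the orientation.

Raising $\varphi_e$ by one costs $a_e+c_e\varphi_e$. We call this the *length* of $e$ for $\varphi$. We use two standard facts about minimum cost flows [AMO93, Chapters 9 and 14].

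**(F1)** If $b(t)-b(t')\le a_e+c_e\varphi_e$ for all $e=(t,t')$, then $\varphi$ minimizes $\mathcal E(\varphi')-\langle b,\partial\varphi'\rangle$ among all flows $\varphi'$.

**(F2)** If $\varphi$ is a minimizer for $d$, then no cycle has negative length. Adding a unit flow along a shortest simple path from $t$ to $t'$ gives a minimizer for $d+t-t'$.

Labels $a_e$ and $a_e+b(t)-b(t')$ are called *equivalent*. A *labelled tree* is a spanning tree $T$ of $\Gamma$ with labels such that $a_e=0$ on the edges of $T$ oriented towards $\gamma$, and $0<a_e<c_e$ off $T$.

Non-negative labels are equivalent to exactly one system of labels for which all distances to $\gamma$ vanish. So distinct labelled trees are inequivalent. If weak inequalities are allowed off $T$, all non-negative labels are equivalent to a labelled tree.

A *quadruple* consists of a ranking of the rows, a ranking of the columns, a reduced shape and a labelled tree. For a face $f$ define $d(f)$ by $d(0)=0$ and
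$$d(x)-d(x-\mathbf e_2)=\alpha_j-\gamma,\qquad d(x)-d(x-\mathbf e_1)=\beta_i-\gamma\qquad\text{for }x=(i,j).$$
To the quadruple we assign the numbers
$$W_x=\Theta(d(x))-\Theta(d(x-\mathbf e_1))-\Theta(d(x-\mathbf e_2))+\Theta(d(x^-)).\tag{2.2}$$
Equivalent labels give the same numbers.

Reduced arrays carry the Lebesgue measure in their $L^2-L$ free entries. Quadruples carry the counting measure on the discrete data, times the Lebesgue measure in the values of $G$ on $\mathcal V\setminus\{(0,0),(0,L),P_0\}$ and in the labels off $T$. The number of these coordinates is also $\binom{L+1}2-1+\binom{L-1}2=L^2-L$.

**Theorem 2.1.** *Up to null sets, (2.2) is a measure-preserving bijection from quadruples onto reduced arrays. The array has the prescribed rankings and the prescribed shape. If $h_P$ is the height function of $\pi_P$, then the minimizer for $d(f)$ is*
$$\varphi_e(f)=h_{e^+}(f)-h_{e^-}(f).\tag{2.3}$$

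### 2.3. Certificates

Consider a periodic function $W$, two rankings, a reduced shape and arbitrary labels. A *certificate* for these data consists of families $\pi_P$ of class $P$, for $P\in\mathcal V$, and functions $\psi_t$ of slope $B(t)$ with $\psi_\gamma=0$, subject to three conditions.

**(C1)** The families $\pi_{(k,0)}$ and $\pi_{(0,l)}$ consist of the first $k$ rows and the first $l$ columns of the rankings.

**(C2)** The function $\psi_t$ supports $\pi_P$ whenever $P$ is a vertex of $t$.

**(C3)** With $\varphi$ given by (2.3), we have $\psi_t(y)-\psi_{t'}(y)\le a_e+c_e\varphi_e(f)$ whenever $e=(t,t')$ and the target $y$ touches the face $f$.

**Lemma 2.2.** *Suppose that a certificate exists. Then:*

*a) each $\pi_P$ is optimal in its class and has weight $G(P)$;*

*b) $\varphi(f)$ is a minimizer for $d(f)$, and (2.2) holds;*

*c) up to equivalence, the labels are given by integer linear forms in $W$ which depend only on the triangulation and the families $\pi_P$.*

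*Proof.* a) By (C2), the families at the vertices of $t$ are $B(t)$-optimal. So $W(\pi_P)-G(P)$ has the same value at these vertices, and it vanishes at the origin.

b) The differences (2.3) across the three sides of a triangle add up to zero. Thus $\partial\varphi(f)$ is the inflow through the boundary of $L\Delta$. By (C1), the inflow through the side assigned to the row $j$ grows by one when $f$ crosses this row upwards. Likewise, the inflow through the side assigned to the column $i$ grows by one when $f$ crosses this column to the right. The total inflow is zero, so $\partial\varphi(f)=d(f)$.

Apply (F1) with $b(t)=\psi_t(y)$. It shows that $\varphi(f)$ is a minimizer, and that $\Theta(d(f))-\langle b,d(f)\rangle$ is the same for the three faces touching $y$. For $y$ in the row $j$ we get
$$\Theta(d(y-\mathbf e_1))-\Theta(d(y^-))=\psi_{\alpha_j}(y).$$
Now $\psi_{\alpha_j}$ supports one family which shifts this row and one which fixes it. Hence $W_y=\psi_{\alpha_j}(y+\mathbf e_1)-\psi_{\alpha_j}(y)$, which is (2.2).

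c) The triangles other than $\gamma$ have area $\frac12$ and the vectors $n_e$ are primitive. By a), all $B(t)$ and $c_e$ are therefore integer forms in $W$.

For each edge $e$ choose a non-contractible cycle $C_e$ in the symmetric difference of $\pi_{e^+}$ and $\pi_{e^-}$. Around a target $y$ on a lift of $C_e$, the function $\varphi_e$ takes two values $n$ and $n+1$. Condition (C3) for $e$ and for $-e$ gives
$$a_e=\psi_t(y)-\psi_{t'}(y)-c_en.$$
By (C2), the increments of $\psi_t$ along $C_e$ are integer forms in $W$. Cycles attached to different sides of $t$ are not parallel, so they share a target. Thus the values of $\psi_t$ on all these cycles are integer forms, up to one additive constant for each $t$. These constants change the labels only by an equivalence. ∎

### 2.4. From arrays to trees. Proof of Proposition 1.1

Call a reduced array *generic* if it has one zero on each antidiagonal and its other entries are linearly independent over $\mathbb Q$. The reduction of the random array is almost surely generic, so the next result contains Proposition 1.1.

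**Proposition 2.3.** *For a generic array, $G$ is a reduced shape and the optimal families $\pi_P$, $P\in\mathcal V$, are unique. They belong to a certificate with non-negative labels.*

*Proof.* **Uniqueness.** The steps $\mathbf e_1,\mathbf e_2$ from one antidiagonal to the next form a cycle of length $2L$, which we call a *zigzag*. A zigzag with at least one vertex removed has at most one perfect matching. So a family with $k+l<L$ is determined by the indicator $Z(\pi)$ of its fixed points.

For integers $m_s$ with zero sum,
$$\sum m_sW(\pi_s)=0\ \text{ and }\ \sum m_s|P(\pi_s)|=0\quad\Longrightarrow\quad\sum m_sZ(\pi_s)=0.\tag{2.4}$$
At the non-zero entries this follows from linear independence. At the zero entries it follows because $Z(\pi)$ sums to $L-|P(\pi)|$ on each antidiagonal. In particular $\pi_P$ is unique if $|P|<L$. The classes $(L,0)$ and $(0,L)$ contain only one family each.

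**Concavity.** Let a lattice point $P$ be a convex combination $\sum w_sP_s$ of classes, and let $h_s$ be the heights of optimal families of these classes. For $U$ uniform on $[0,1)$, the function $\lfloor\sum w_sh_s+U\rfloor$ defines a random family of class $P$. Its expected step indicators are the averages of those of the given families. Hence $G(P)\ge\sum w_sG(P_s)$, and $G$ agrees on lattice points with its concave envelope.

If equality holds and $P\in\mathcal V$, the random family equals $\pi_P$ almost surely. Then all the given families equal $\pi_P$. So the vertex set of the subdivision into domains of linearity is $\mathcal V$.

A zigzag with one source and one target removed has a perfect matching. So the zeros of $W$ are the fixed points of a family, and this is the only family of weight $|W|$ with $k+l<L$. The cell along the hypotenuse is therefore a triangle $\gamma$ with $B(\gamma)=0$. Every other cell has no lattice points except its vertices, so it is a triangle or a parallelogram.

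**Potentials.** Let $t$ be a cell, $B=B(t)$, and $\pi$ the family at one of its vertices. Put $K_B(x,y)=K(x,y)+B\cdot(y-x)/L$. For each source $x$, draw arrows from $\pi(x)$ to the other two neighbours $y$ of $x$, with lengths $K_B(x,y)-K_B(x,\pi(x))$.

This directed graph on $\mathbb T$ is strongly connected, because it is connected and all in-degrees and out-degrees equal two. The length of a simple cycle is the loss in $W(\pi)-B\cdot P(\pi)$ caused by switching $\pi$ along it. So there are no negative cycles, and there is a cycle of length zero.

Let $\psi_t(y)$ be $B\cdot y/L$ plus the distance from $y$ to a fixed point of this cycle. Then $\psi_t$ supports $\pi$, and *the minimum of $K(x,y)+\psi_t(y)$ is attained at least twice for every $x$*. For $t=\gamma$ we take $\psi_\gamma=0$, which has the same properties.

**There are no parallelograms.** Let $\pi_1,\dots,\pi_4$ be the families at consecutive vertices of a parallelogram $t$, viewed as indicators of edges. Put $\omega=\pi_1-\pi_2+\pi_3-\pi_4$. The symmetric differences $\pi_1\triangle\pi_2$ and $\pi_1\triangle\pi_4$ share an edge, and $\omega\ne0$ on this edge.

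By (2.4), $\omega$ vanishes on the steps $x\to x$. It also sums to zero at each vertex, so it is non-zero on an entire zigzag. Then $\psi_t$ is constant along an antidiagonal, and $B_1(t)=B_2(t)$.

Thus $W(\pi_s)$ is an affine function of $|P(\pi_s)|$. Now (2.4) gives an affine relation between $Z(\pi_1),Z(\pi_2),Z(\pi_3)$. This is impossible for three distinct $0/1$ vectors.

**Labels.** Let $e=(t,t')$, $\pi=\pi_{e^+}$ and $\pi'=\pi_{e^-}$. Switching $\pi$ along any one cycle of $\pi\triangle\pi'$ gives a family supported by both $\psi_t$ and $\psi_{t'}$. By uniqueness this family is $\pi'$. So $\pi\triangle\pi'$ is a single cycle $C_e$. Its lifts cut the plane into strips, on which $\varphi_e$ takes consecutive integer values.

The function $\chi=\psi_t-\psi_{t'}$ is constant on each lift. Its slope is $c_en_e$, while the slope of $\varphi_e$ is $n_e$. So for some number $a_e$ we have $\chi=a_e+c_en$ on the lift between the strips $n$ and $n+1$, for all $n$. Reversing $e$ gives $a_e+a_{-e}=c_e$. Condition (C3) holds on the lifts.

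Let $y=\pi(x)$ lie inside the strip $n$. Pass from $y$ to a second minimizer $y'$ of $K(x,\cdot)+\psi_{t'}$. Since $\psi_t$ supports $\pi$, we have $\chi(y)\le\chi(y')$.

Repeating this step, we reach the boundary of the strip. Indeed, otherwise we would find an alternating cycle on the torus disjoint from $C_e$. Switching along it would give a third $B(t')$-optimal family with its class on the line through $e^+$ and $e^-$. Hence $\chi(y)\le a_e+c_en$, which proves (C3).

Finally, subtract from each $\psi_t$ its value at $(1,1)$ and pass to the corresponding equivalent labels. Since $\varphi(0)=0$, condition (C3) shows that these are non-negative. ∎

### 2.5. From trees to arrays

**Proposition 2.4.** *For almost every quadruple, (2.2) is a reduced array which admits a certificate.*

*Proof.* Two distinct flows with the same divergence differ off $T$. So for almost every quadruple each $d$ has a unique minimizer $\varphi[d]$. Put $\varphi(f)=\varphi[d(f)]$, so that $\varphi(0)=0$, and
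$$\psi_t(y)=\Theta(d(y^-)+t-\gamma)-\Theta(d(y^-)).$$

**Periodicity.** The two coordinates of $n_e$ are flows $n^1,n^2$ with $\partial n^r=d(f+L\mathbf e_r)-d(f)$. By (1.1),
$$\mathcal E(\varphi+n^r)=\mathcal E(\varphi)+\mathcal E(n^r)+\langle B_r,\partial\varphi\rangle.$$
Hence $\varphi[d+\partial n^r]=\varphi[d]+n^r$. It follows that $W$ is periodic and $\psi_t$ has slope $B(t)$.

**Families.** Since $\partial\varphi(f)=d(f)$, there is a unique function $P\mapsto h_P(f)$ which satisfies (2.3) and has the boundary values required by (C1). As a function of $f$ it has slope $(-l,k)$.

Fix $x=(i,j)$ and write $\alpha=\alpha_j$, $\beta=\beta_i$. By (F2), the three differences of $\varphi$ corresponding to (2.1) are unit flows along simple paths from $\alpha$ to $\gamma$, from $\gamma$ to $\beta$ and from $\alpha$ to $\beta$. Each path, prolonged to the two boundary sides, cuts $L\Delta$ in two. So each difference (2.1) of $h_P$ takes two values as $P$ varies, and the boundary values show that these are $0$ and $1$. Thus $h_P$ defines a family $\pi_P$ of class $P$.

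**Condition (C3).** Let $f$ be $y^-$, $y-\mathbf e_1$ or $y-\mathbf e_2$, where $y=(i,j)$. By (F2), up to a constant independent of $t$, the number $\psi_t(y)$ is the distance for $\varphi(f)$ from $t$ to $\gamma$, $\alpha_j$ or $\beta_i$ respectively. So (C3) is the triangle inequality.

**Condition (C2).** Put $d^*=d(x)+\gamma$. When $\nu,\nu',\nu''$ are the symbols $\alpha,\beta,\gamma$ in some order, let
$$M_\nu=\Theta(d^*-\nu)+\Theta(d^*-\nu'-\nu''+t).$$
Up to a common additive constant, $K(x,y)+\psi_t(y)$ equals $M_\gamma$, $M_\beta$, $M_\alpha$ for $y=x$, $x+\mathbf e_1$, $x+\mathbf e_2$ respectively.

Let $\mathcal V_\nu$ be the set of $P$ for which $\pi_P(x)$ is the target corresponding to $M_\nu$. This set is cut off by the above path between $\nu'$ and $\nu''$. It contains neither endpoint of the boundary side assigned to $\nu$.

Suppose that $t$ has a vertex in $\mathcal V_\nu$. We must show $M_\nu\le M_{\nu'}$. With distances taken for the flow $\varphi[d^*-\nu'']$, fact (F2) turns this into
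$$\operatorname{dist}(\nu'',\nu)+\operatorname{dist}(t,\nu')\le\operatorname{dist}(\nu'',\nu')+\operatorname{dist}(t,\nu).$$
Every path from $t$ to $\nu$ visits a triangle with vertices both inside and outside $\mathcal V_\nu$. Such a triangle lies on the shortest path from $\nu''$ to $\nu'$. Exchanging the tails of the two paths there proves the inequality.

Finally, $\psi_\gamma=0$ supports $\pi_{(L,0)}$, so $W\ge0$. It also supports $\pi_{P_0}$, so $W$ vanishes at the fixed points of this family, one on each antidiagonal. ∎

### 2.6. Proof of Theorem 2.1

Near almost every quadruple, the minimizers $\varphi(f)$ and the families $\pi_P$ are constant. There (2.2) is an integer linear map into the space of functions vanishing at the fixed points of $\pi_{P_0}$. By Lemma 2.2 a) and c), it has an integer linear left inverse. The dimensions agree, so it preserves volume locally.

In particular, almost every quadruple gives a generic array. Such an array determines its rankings, its shape and its optimal families, and then its labelled tree by Lemma 2.2 c). This proves injectivity.

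By Proposition 2.3 and Lemma 2.2 b), every generic array is given by (2.2), possibly with weak inequalities for the labels. The map (2.2) has countably many linear pieces, so exceptional quadruples have a null image. This proves surjectivity. The remaining claims are in Lemma 2.2. ∎

## 3. Routes and random spanning trees

### 3.1. Proof of Theorem 1.2

The minima of the antidiagonals of the random array are independent $\operatorname{Exp}(L)$ variables. The reduced array is independent of them and has density $L^{-L}e^{-|W|}$, where $|W|=G(L,0)$ depends only on its shape.

By Theorem 2.1, the rankings are uniform and independent of the shape and the tree. Integrating over the labels gives
$$\mathbb P(T\mid G)\ \propto\ \prod_{e\notin T}c_e\ \propto\ \prod_{e\in T}c_e^{-1}.\tag{3.1}$$

By translation invariance we may take $x=(1,1)$. Then $d(x-\mathbf e_1)=\alpha_1-\gamma$ and $d(x-\mathbf e_2)=\beta_1-\gamma$. The minimizers are the paths in $T$ from $\alpha_1$ and from $\beta_1$ to $\gamma$.

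By (2.1) and (2.3), the route of $x$ is the support of their difference. It is therefore the path in $T$ from $\alpha_1$ to $\beta_1$. By Wilson's theorem [Wil96], under (3.1) this path is the loop-erased walk. ∎

### 3.2. The dual tree

The sides of the triangulation dual to the edges outside $T$ form a spanning tree with wired boundary. Its law is proportional to the product of the numbers $c_e$. It is generated by Wilson's algorithm from the walk on $\mathcal V$ with *conductances* $c_e$, stopped on the boundary. This walk is a martingale, because (1.1) gives $\sum c_en_e=0$ around each interior vertex.

Let $\overline P$ be the boundary vertex at which the branch from $P$ ends. The branch does not cross the route of $x=(1,1)$. So $\pi_P$ uses $x$ if and only if $\pi_{\overline P}$ does. Given the shape and the tree, this has probability $|\overline P|/L$, since the rankings are uniform. For $P=\lfloor Lu\rfloor$ and $Q=\lfloor Lv\rfloor$ we obtain
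$$\frac1L\,\mathbb E\,\big|\,|\overline P|-|\overline Q|\,\big|\ \le\ D_L(u,v)\ \le\ \mathbb P(\overline P\ne\overline Q).\tag{3.2}$$

## 4. The limit shape

To use (3.2) we need the large-scale behaviour of the conductances. Let $G$ be the shape of the random array and put $g_L(u)=L^{-2}G(Lu)$.

**Proposition 4.1.** *In probability, locally uniformly inside $\Delta$,*
$$g_L(p,q)\longrightarrow\sigma(p,q):=\Big(\sqrt{p(1-q)}+\sqrt{q(1-p)}\Big)^2.$$

### 4.1. A variational problem

Write $p=\sin^2(\theta_1/2)$ and $q=\sin^2(\theta_2/2)$, so that $\theta:=\theta_1+\theta_2<\pi$ inside $\Delta$. Put $s_r=\sin\theta_r$ and $s=\sin\theta$. Let
$$z=z_1+iz_2,\qquad z_1=\frac{s_2\cos\theta_1}{s},\qquad z_2=\frac{s_1s_2}s.$$
This is the apex of the triangle with base $[0,1]$ and base angles $\theta_1,\theta_2$. It identifies the interior of $\Delta$ with the upper half-plane. These coordinates are suggested by the Joyce construction for critical points of $\int\log\det\operatorname{Hess}$; see [Don09].

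We have $\sigma=\sin^2(\theta/2)$ and $\nabla\sigma=(s/s_1,s/s_2)$. Differentiating again gives $\det\operatorname{Hess}\sigma=4/z_2^2$ and
$$S:=(-\operatorname{Hess}\sigma)^{-1}=\frac1{2s^2}\begin{pmatrix}s_1^3/s_2&s_1s_2\cos\theta\\ s_1s_2\cos\theta&s_2^3/s_1\end{pmatrix}.$$
We write $S:H=\operatorname{tr}(SH)$.

**Lemma 4.2.** *Let $g$ be concave inside $\Delta$ with $p+q\le g\le1$. Let $H$ be the density of the absolutely continuous part of $-\operatorname{Hess}g$. Then $\int_\Delta\log\det H\le\frac12$, with equality only for $g=\sigma$.*

*Proof.* The divergence of $S$ is
$$V=\Big(\frac{2s_1\cos\theta_1}{s_2s^2},\frac{2s_2\cos\theta_2}{s_1s^2}\Big),\qquad\text{and}\qquad V_1\,dq-V_2\,dp=dz_1.$$
Let $F$ be smooth on the closed quadrant and supported in $\{p+q<1\}$. Then $(S:\operatorname{Hess}F)\,dp\wedge dq$ is the differential of
$$(S\nabla F)_1\,dq-(S\nabla F)_2\,dp-F\,dz_1.$$
In the coordinates $\theta_1,\theta_2$ this form is smooth away from the origin and vanishes along both axes. On a small arc around the origin the first two terms are negligible, while $z_1$ runs from $1$ to $0$. Stokes' theorem gives
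$$\int_\Delta S:\operatorname{Hess}F=F(0,0).\tag{4.1}$$

The function $1-g$, extended by zero beyond the hypotenuse, is convex on the open quadrant and is at most $1$. Replace its argument $u$ by $u+(\varepsilon,\varepsilon)$, mollify, and apply (4.1). As $\varepsilon\to0$ we get $\int S:(-\operatorname{Hess}g)\le1$, where the integral is over the open triangle and includes the singular part.

Next, $\int_\Delta\log s_r=\frac12(\log2-1)$. The image of the area measure under $\theta$ has density $\frac18(\sin\theta-\theta\cos\theta)$, which gives $\int_\Delta\log s=\frac12\log2-\frac34$. Hence $\int_\Delta\log(4/z_2^2)=\frac12$.

By strict concavity of $\log\det$,
$$\log\det H\le\log(4/z_2^2)+S:H-2,$$
with equality only if $H=S^{-1}$. Integration proves the inequality of the lemma.

In the case of equality, $H=S^{-1}$ almost everywhere and there is no singular part. So $g-\sigma$ is affine and vanishes on the hypotenuse, that is, $g=\sigma+\kappa(1-p-q)$. The bound $g\ge0$ at the origin gives $\kappa\ge0$. Since $1-\sigma$ vanishes to second order inside the hypotenuse, $g\le1$ gives $\kappa\le0$. ∎

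### 4.2. Proof of Proposition 4.1

Let $\mu=G(L,0)-G(P_0)$ be the sum of the minima of the antidiagonals. By Section 3.1, the density of $G$ with respect to its $2L-1$ free boundary values and its interior values is
$$(L!)^2\,\frac{\mu^{L-1}}{(L-1)!}\,e^{-|W|}\sum_T\prod_{e\notin T}c_e\qquad\text{on }\{\mu>0\}.$$

For an interior vertex $P$ let $A_P$ be the area of the polygon with the vertices $B(t)$, $t\ni P$. These areas are the atoms of the Monge–Ampère measure $\mathrm{MA}_G$. Together with the boundary values they determine $G$, by Alexandrov's comparison principle [Gut01, Section 1.4].

The side of this polygon dual to $PP'$ has length $c_{PP'}\|P-P'\|$. When $G(P)-G(P')$ grows at unit speed, this side moves outwards at speed $1/\|P-P'\|$. Therefore
$$dA_P=\sum_{P'}c_{PP'}\big(dG(P)-dG(P')\big).$$
By the matrix-tree theorem, the Jacobian of the passage from interior values to areas is exactly $\sum_T\prod_{e\notin T}c_e$. So this sum disappears from the density.

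Integrating over the areas and the boundary values, we get for all $\eta_P>0$, $m>0$ and $0<\varepsilon<1$
$$\mathbb P\Big(\big||W|-L^2\big|\le\varepsilon L^2,\ \sum_P\eta_PA_P\le mL^2\Big)\le e^{(m-1+\varepsilon)L^2+O(L\log L)}\prod_P\eta_P^{-1}.\tag{4.2}$$

By concavity, $(p+q)|W|\le L^2g_L\le|W|$. Also $|W|/L^2\to1$, and uniformly bounded concave functions form a compact set. So it suffices to show that each $g\neq\sigma$ as in Lemma 4.2 has a neighbourhood whose probability tends to zero.

Let $\varrho$ be the distance to $\partial\Delta$. A bounded concave function has gradient $O(1/\varrho)$, so $\mathrm{MA}_g\{\varrho\ge r\}=O(r^{-2})$. Hence $\varrho^3\mathrm{MA}_g$ is a finite measure which depends weakly continuously on $g$.

The absolutely continuous part of $\mathrm{MA}_g$ has density $\det H$. Consider functions $\eta=\varrho^3e^w$ with $w$ continuous on $\Delta$. The variational formula for relative entropy and Lemma 4.2 give
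$$\inf_w\Big(\int\eta\,d\mathrm{MA}_g-\int_\Delta\log\eta\Big)=\int_\Delta(1+\log\det H)<1.$$
Choose $\eta$, $m$ and $\varepsilon$ such that $\int\eta\,d\mathrm{MA}_g<m<1-\varepsilon+\int_\Delta\log\eta$, and put $\eta_P=\eta(P/L)$. If $g_L$ is close to $g$, then
$$\sum_P\eta_PA_P=L^2\int\eta\,d\mathrm{MA}_{g_L}\le mL^2.$$
For this choice the right-hand side of (4.2) tends to zero. ∎

## 5. Random walk on the triangulation

We now fix a deterministic sequence of shapes with $g_L\to\sigma$, and we scale the triangulations by $1/L$. As $\sigma$ is strictly concave, their mesh tends to zero on compact subsets of the interior of $\Delta$. We use two external results.

**Fact 5.1** ([BCLR25, Theorem 1]). *Let piecewise linear concave functions converge locally uniformly to a smooth function $\sigma$ with negative definite Hessian, and let the conductances be given by (1.1). In a relatively compact smooth domain, the discrete harmonic functions with given continuous boundary data converge uniformly to the solution of $(\operatorname{Hess}\sigma)^{-1}:\operatorname{Hess}h=0$ with these data.*

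**Fact 5.2** ([YY11, Theorem 1.1], extending [LSW04]). *Consider a sequence of planar networks. Suppose that their walks, started near $0$ and stopped on leaving the unit disc, converge to Brownian motion from $0$ up to time parametrization. Then the reversed loop-erasures converge to radial $\mathrm{SLE}_2$ from a uniform boundary point.*

In [YY11] this is stated for a sequence of dilations of one graph with straight edges. The version above follows by subdividing the edges and nesting the graphs, each attached by a single edge to the starting vertex of the next.

Let $\mathsf P$ be the law of the walk from Section 3.2. Let $\widetilde{\mathsf P}$ be the law of the walk with the conductances $c_{PP'}\sqrt{z_2(P)z_2(P')}$.

**Proposition 5.3.** *Let $U$ be a smooth domain whose closure lies inside $\Delta$. Start the walks at points converging to a point of $U$, and stop them on leaving $U$.*

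*a) Up to time parametrization, under $\mathsf P$ they converge to the diffusion with the generator $S:\operatorname{Hess}$.*

*b) Up to time parametrization, under $\widetilde{\mathsf P}$ they converge to Brownian motion in the coordinate $z$.*

*c) Fix an interior point $u$ and $m\ge1$. If $U$ is a small enough neighbourhood of $u$, then $R=d\widetilde{\mathsf P}/d\mathsf P$ satisfies $\limsup_L\mathsf E[R^m+R^{-m}]\le C(u,m)$.*

*Proof.* We have $p=\frac12\big(1-\frac{z_1}{|z|}\big)$ and $q=\frac12\big(1-\frac{1-z_1}{|1-z|}\big)$. Both functions are annihilated by
$$\mathcal A=\partial_{z_1}^2+\partial_{z_2}^2-z_2^{-1}\partial_{z_2},$$
and the Gram matrix of their $z$-gradients is proportional to $S$. So $\mathcal A$ is a positive multiple of $S:\operatorname{Hess}$.

a) Let $\Sigma(P)$ be the covariance matrix of one step from $P$. Run the walk $X$ in a slightly larger domain, with the clock $\sum_n\operatorname{tr}\Sigma(X_n)$. It is a martingale with uniformly small steps. Hence the pair $(X,\sum_n\Sigma(X_n))$ is tight, and each limit is a continuous martingale together with its quadratic variation.

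By Fact 5.1, $h(X)$ is a martingale in the limit whenever $\mathcal Ah=0$. Itô's formula then gives $\operatorname{Hess}h:d\langle X\rangle=0$. The five solutions
$$1,\quad z_1,\quad z_2^2,\quad z_1z_2^2,\quad z_2^4-4z_1^2z_2^2$$
have linearly independent 2-jets at every point. So their Hessians in $(p,q)$ span the orthogonal complement of $S$. Thus $d\langle X\rangle$ is proportional to $S$, which identifies the limit.

b) Put $F=\sqrt{z_2}$, and let $\Lambda$ be the value of the clock at the exit from $U$. The steps have mean zero, so Taylor's formula gives
$$R=\prod_n\frac{F(X_{n+1})}{\mathsf E[F(X_{n+1})\mid X_n]}=\frac{F(X_{\rm exit})}{F(X_0)}\exp\Big(-\sum_n\frac{\operatorname{Hess}F:\Sigma}{2F}(X_n)+o(1)\Lambda\Big).$$
Jointly with the walk, this converges to a Girsanov density of mean one. That density adds $2\nabla_z\log F\cdot\nabla_z=z_2^{-1}\partial_{z_2}$ to $\mathcal A$, and the result is the Laplacian.

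c) The last formula gives $|\log R|\le C(1+\Lambda)$. By optional stopping, $\mathsf E\Lambda\le(\operatorname{diam}U)^2+o(1)$ from every starting point. The Markov property gives $\mathsf E\Lambda^n\le n!\,(\sup\mathsf E\Lambda)^n$. So $\mathsf Ee^{mC\Lambda}\le2$ if $U$ is small and $L$ is large. ∎

## 6. The exponent 3/4

### 6.1. An estimate for $\mathrm{SLE}_2$

The exponent below, and the boundary martingale in the proof, come from [LSW01]. We prove the particular form which we need. From now on $c$ and $C$ denote positive constants.

**Lemma 6.1.** *Let $\Upsilon$ be radial $\mathrm{SLE}_2$ in the unit disc. Start an independent Brownian motion at a point $\zeta$ with small $|\zeta|=\delta$. It reaches the radius $\frac12$ before hitting $\Upsilon$ with probability at most $C\delta^{3/4}$. It reaches the radius $1$ before hitting $\Upsilon$ with probability at least $c\delta^{3/4}$.*

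*Proof.* Let $f_\tau$ be the Loewner maps, rotated so that the tip is sent to $1$. Write $f_\tau(w)=e^{i\vartheta-Y}$ and $N=\cosh Y-\cos\vartheta$. The process $(\vartheta,Y)$ has the generator
$$\mathcal L=\partial_\vartheta^2+\frac{\sin\vartheta}N\partial_\vartheta-\frac{\sinh Y}N\partial_Y.$$

**Upper bound.** For $\Phi=\sqrt N\sinh Y$ a direct computation gives
$$\mathcal L\Phi=-\tfrac34\big(1+N^{-2}\sinh^2Y\big)\Phi.$$
So $\mathbb E\Phi_\tau\le Ce^{-3\tau/4}$ for $|w|\ge\frac14$. Since $Y'\le-Y/N$, we have $\int_\tau^{\tau+1}(Y^2N)^{-1}\le Y_{\tau+1}^{-2}$. Jensen's inequality then gives $Y_{\tau+1}\le\int_\tau^{\tau+1}\Phi$. Hence
$$\mathbb EY_\tau(w)\le Ce^{-3\tau/4}.$$

Choose $\tau$ with $e^{-\tau}=8\delta$. By Koebe's theorem, $\Upsilon[0,\tau]$ avoids the open disc of radius $2\delta$. The function $Y_\tau$ is the Green function of the slit disc with the pole at $0$. It dominates the Green function of the part of this domain inside the radius $\frac12$.

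Apply Dynkin's formula in the latter domain to a smooth non-negative cutoff which equals $0$ for $|w|\le\frac14$ and $1$ for $|w|\ge\frac12$. It shows that Brownian motion from $0$ reaches the radius $\frac12$ before $\Upsilon[0,\tau]$ with conditional probability at most $C\int_{1/4<|w|<1/2}Y_\tau$. Harnack's inequality transfers this to $\zeta$, and taking expectations gives the bound.

**Lower bound.** For $w$ on the unit circle, with $\vartheta\in(0,2\pi)$, we have $\partial_\tau\log|f_\tau'(w)|=-1/(2\sin^2\frac\vartheta2)$. By Itô's formula, $e^{3\tau/4}|f_\tau'(w)|\sin\frac\vartheta2$ is a martingale; it is bounded on bounded time intervals.

Let $I\subset(0,2\pi)$ be the image of the circle at the time $\tau$ chosen above. Integrating over $w$ gives
$$\mathbb E\int_I\sin\tfrac\vartheta2\,d\vartheta=4e^{-3\tau/4}.$$
The length $|I|$ is $2\pi$ times the harmonic measure of the circle from $0$. So $\mathbb E|I|\le Ce^{-3\tau/4}$ by the first part. Consequently $\mathbb E|I\cap J|\ge c\delta^{3/4}$ for some fixed compact interval $J\subset(0,2\pi)$.

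The distortion theorem and the Schwarz lemma give $\frac1{18}\le|f_\tau(\zeta)|\le\frac12$. The image of the rest of the curve is a new $\mathrm{SLE}_2$. With probability bounded below, it avoids a fixed neighbourhood of the arc $J$ and a tube of fixed width joining this arc to $f_\tau(\zeta)$. On this event the Brownian motion exits through $I\cap J$ with probability at least $c|I\cap J|$. ∎

### 6.2. Two branches in a small disc

Let $U$ be a small disc in the coordinate $z$, centred at $z(u)$ and rescaled to the unit disc. Let $\delta$ be the distance from $u$ to $v$ in this coordinate. For fixed $U$ it is comparable to $\|u-v\|$.

Let $X,X'$ be independent walks from $P/L$ and $Q/L$, with $P,Q$ as in (3.2), stopped on leaving $U$. Let $\Upsilon,\Upsilon'$ be their loop-erasures. Let $E$ be the event that $X'$ avoids $\Upsilon$ inside $U$. On $E$, the paths $\Upsilon,\Upsilon'$ are two branches of the spanning tree wired outside $U$. Let $E_\kappa\subset E$ be the event that, in addition, each branch stays at distance at least $\kappa$ from the endpoint of the other.

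**Lemma 6.2.** *Given $\varepsilon>0$, one can choose $U$ and $\kappa$ such that for small $\delta$*
$$\limsup_L\mathsf P(E)\le C\delta^{3/4-\varepsilon},\qquad\liminf_L\mathsf P(E_\kappa)\ge c\delta^{3/4+\varepsilon}.$$
*These choices and constants depend only on $u$ and $\varepsilon$.*

*Proof.* Under $\widetilde{\mathsf P}$, the pair $(\Upsilon,X')$ converges to the pair in Lemma 6.1, by Proposition 5.3 b) and Fact 5.2.

If the limit paths are disjoint, so are the discrete paths for large $L$. If the Brownian motion hits the curve, it immediately makes loops around the hitting point, and by planarity the discrete paths meet. Therefore
$$c\delta^{3/4}\le\liminf_L\widetilde{\mathsf P}(E)\le\limsup_L\widetilde{\mathsf P}(E)\le C\delta^{3/4}.$$

Brownian motion started at the radius $\frac12$ comes within $\kappa$ of a given boundary point, before leaving the disc, with probability $O(\kappa)$. Combine this with the upper bound of Lemma 6.1 and the Markov property. In the limit, the probability that $E$ holds and $X'$ comes within $\kappa$ of the endpoint of $\Upsilon$ is at most $C\kappa\delta^{3/4}$.

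The law of the two branches does not depend on the order in Wilson's algorithm. After a Möbius change of the coordinate, the same bound thus holds with their roles exchanged. So $\liminf_L\widetilde{\mathsf P}(E_\kappa)\ge\frac c2\delta^{3/4}$ for a small fixed $\kappa$.

For any event $A$ of the two walks, Hölder's inequality and Proposition 5.3 c) give, for large $L$,
$$\widetilde{\mathsf P}(A)\le C\,\mathsf P(A)^{1-1/m},\qquad\mathsf P(A)\le C\,\widetilde{\mathsf P}(A)^{m/(m+1)}.$$
Take $m$ large and then $U$ small. ∎

### 6.3. Proof of Theorem 1.3

We first keep the shapes deterministic.

**Upper bound.** If $\overline P\ne\overline Q$, the two starting vertices are not connected by tree edges inside $U$. Wiring all vertices outside $U$ makes the set of tree edges inside $U$ stochastically smaller [LP16, Section 10.1]. So the probability that $\overline P\ne\overline Q$ is at most $\mathsf P(E)$.

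**Lower bound.** We generate the whole dual tree by cycle popping [Wil96]. Each interior vertex carries a stack of independent steps of the walk, and the final tree does not depend on the order in which cycles are popped.

Follow the arrows from the first starting vertex, popping cycles, until the path leaves $U$. Then do the same from the second one, stopping if it meets the first path. On $E_\kappa$ this produces $\Upsilon$ and $\Upsilon'$, and all unexamined arrows are still independent.

Now continue the first path, and afterwards the second, by independent walks from their endpoints. Suppose that the first continuation avoids $\Upsilon'$, and that the second avoids both $\Upsilon$ and the first continuation. Then they end at $\overline P/L$ and $\overline Q/L$.

Choose $\varepsilon_0<\frac13$ such that the closure of $U$ lies in $\{\varepsilon_0<p+q<1-\varepsilon_0\}$. There are two disjoint tubes, compactly contained in the interior of $\Delta$, with the following properties:

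- each starts at one of the two endpoints and meets the closure of $U$ only within distance $\kappa/3$ of it;
- the first stays in $\{p+q<1-\varepsilon_0\}$ and leads to $\{p+q<\varepsilon_0/2\}$;
- the second stays in $\{p+q>\varepsilon_0\}$ and leads to $\{p+q>1-\varepsilon_0/2\}$.

By Proposition 5.3 a) and the support theorem for elliptic diffusions, the continuations follow these tubes with probability bounded below. The bound is uniform, because pairs of $\kappa$-separated points of the circle form a compact set.

Along the walk, $p+q$ and $1-p-q$ are non-negative martingales. So with probability at least $\frac14$, the first continuation afterwards stays in $\{p+q<\varepsilon_0\}$ and the second in $\{p+q>1-\varepsilon_0\}$. All avoidance conditions then hold, and $|\overline Q|-|\overline P|\ge L/3$. Thus, for large $L$,
$$\frac1L\,\mathbb E\,\big|\,|\overline P|-|\overline Q|\,\big|\ge c\,\mathsf P(E_\kappa),$$
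with $c$ independent of $\delta$.

**Random shapes.** By Proposition 4.1 and Skorokhod's theorem, we may assume that $g_L\to\sigma$ almost surely. The constants above do not depend on the sequence of shapes. Fatou's lemma, (3.2) and Lemma 6.2 give
$$c\,\delta^{3/4+\varepsilon}\le\liminf_LD_L(u,v)\le\limsup_LD_L(u,v)\le C\,\delta^{3/4-\varepsilon}.$$
Since $\varepsilon$ is arbitrary, the constants can be absorbed into the exponents for small $\|u-v\|$. ∎
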